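\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section} \swapnumbers

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Mixing for non-polynomial wave equations]{Exponential mixing for non-polynomial wave equations with degenerate white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
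We study damped wave equations in up to three space dimensions which are driven by finitely many Brownian motions. We prove unique ergodicity and exponential mixing for real analytic, dissipative nonlinearities of at most cubic growth. Our condition on the noise involves neither the damping nor the nonlinearity, and on a domain in $\R^d$ it is met with $d+1$ Brownian motions. As a special case, the sine-Gordon equation on an interval is mixing under a single Brownian motion.
\end{abstract}
\maketitle

\section{Introduction}

A damped wave on a spatial domain $M$, subject to a random force, is described by the stochastic partial differential equation (SPDE)
\begin{align}\label{wave}
\partial_t^2 u + \gamma \partial_t u + (m - \Delta) u + f(u) = h + \sum_{i=1}^n g_i \dot{W}^i .
\end{align}
Here $\gamma > 0$ is the damping, $m \geq 0$ is a mass term, $h$ is a static force, and the functions $g_1,\ldots,g_n$ are the profiles through which the independent Brownian motions $W^1,\ldots,W^n$ act. The choice $f(u) = \beta \sin u$ gives the sine-Gordon equation. One calls (\ref{wave}) mixing if the law of $(u,\partial_t u)$ converges to an invariant measure which does not depend on the initial state.

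The first uniqueness result for the invariant measure, under a smallness condition on $f'$, is due to Barbu and Da Prato \cite{BD}. Martirosyan \cite{Mart} proved exponential mixing for subcubic nonlinearities, and the sine-Gordon equation has also been treated in \cite{GMR, LLSW}. In \cite{Mart, GMR, LLSW} the noise acts directly on all determining modes, so that the required number $n$ grows when the damping decreases or the nonlinearity increases.

In this paper, we consider the hypoelliptic situation, where $n$ is fixed and the nonlinearity has to carry the noise to the remaining modes. Glatt-Holtz, Mattingly and Richards \cite[Sec.~1]{GMR} single out this situation as unexplored for their examples, which include the sine-Gordon equation. The theory of Hairer and Mattingly \cite{HM06, HM11} does not apply for two reasons: it needs parabolic smoothing, and it needs a polynomial nonlinearity, see \cite[Sec.~1]{HM11}.

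The first obstacle has been overcome recently. Liu and Lu \cite{LL} obtained a spectral gap for the three-dimensional cubic wave equation with Brownian forcing of finite rank, which is the result closest to ours. For bounded noise we refer to \cite{LWXZZ} for cubic wave equations and to \cite{CXZ} for Schr\"odinger equations. Non-polynomial coefficients have been admitted for parabolic equations, in the H\"ormander theorem of \cite{GH} and, by means of the comparison principle, in \cite{BS}. However, for non-polynomial wave equations the hypoelliptic problem has, to our knowledge, remained open.

Our goal is to solve this problem for analytic nonlinearities. We will show that (\ref{wave}) is exponentially mixing whenever $f$ is real analytic, dissipative and of at most cubic growth, and the vector $g = (g_1,\ldots,g_n)$ takes linearly independent values at distinct points of $M$. The domain, the damping, the static force and the size of the noise are arbitrary.

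The main idea comes from interest rate theory. Tappe \cite[Sec.~4]{Tappe} observed that for the cumulant generating function $\Psi$ of a L\'evy process with jumps, whose Taylor series does not terminate, the functions
\begin{align}\label{dilates}
\Psi(\theta \Lambda_1 + \Lambda_2), \quad \theta \in (a,b)
\end{align}
span an infinite dimensional space. In \cite{Tappe} this is an obstruction, because it prevents a term structure model from staying on finite dimensional affine manifolds. For us the same effect spreads the noise. The directions which the noise reaches in (\ref{wave}) are the Taylor coefficients of
\begin{align*}
\theta \mapsto f(u + \theta \cdot g), \quad \theta \in \R^n,
\end{align*}
where $u$ is the current state. This is (\ref{dilates}) with $f$ in place of $\Psi$. We need more than infinite dimension, namely a dense span for every offset $u$, and we obtain it by replacing the Vandermonde argument of \cite{Tappe} with a Fourier argument.

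The text is arranged as follows. Section \ref{sec-coupling} contains two general results about couplings. In Section \ref{sec-model} we introduce the equation and state the main theorem. We show in Section \ref{sec-spread} that the noise reaches a dense set of directions, and in Section \ref{sec-access} that there is an accessible state. The main theorem is proved in Section \ref{sec-mixing}, and Section \ref{sec-sine} is devoted to the sine-Gordon equation. The a priori estimates are collected in Appendix \ref{app}.

\section{Couplings for Markov chains driven by Wiener paths}\label{sec-coupling}

In this section, $H$ is a separable Hilbert space. For a continuous function $\cc : H \times H \to \R_+$ we denote by $\cW_{\cc}(\mu,\nu)$ the infimum of $\int \cc \, d\pi$ over all couplings $\pi$ of $\mu$ and $\nu$. This quantity is jointly convex under mixtures \cite[Thm.~4.8]{Villani}, which allows us to iterate one-step estimates. The first result is a version of the weak Harris theorem of Hairer, Mattingly and Scheutzow \cite{HMS}. We include their argument, because our $\cc$ will not be symmetric.

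\begin{lemma}\label{lem-harris}
Let $P$ be a Markov kernel on $H$, and let $Q : H \to [1,\infty)$ and $\cc : H \times H \to [0,1]$ be continuous. We suppose that the following conditions are satisfied:
\begin{enumerate}
\item $PQ \leq Q/8 + b$ for some $b > 0$.
\item $\cW_{\cc}(P(x,\cdot),P(y,\cdot)) \leq \cc(x,y)/2$ whenever $\cc(x,y) < 1$.
\item There are $N \in \mathbb{N}$ and $p \in (0,1)$ with $\cW_{\cc}(P^N(x,\cdot),P^N(y,\cdot)) \leq 1-p$ whenever $Q(x), Q(y) \leq 32 b$.
\end{enumerate}
Then there exists $\varrho < 1$ such that for all $k \in \mathbb{N}_0$ and $x,y \in H$ we have
\begin{align*}
\cW_{\cc}(P^{kN}(x,\cdot),P^{kN}(y,\cdot)) \leq \varrho^k \big(1 + Q(x) + Q(y)\big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
By (2), the kernel $P$ never increases $\cW_{\cc}$, and hence (2) also holds for $P^N$. We set $V := Q(x)+Q(y)$, $B := 4b$, $\beta := \min\{1,p/(4B)\}$ and $\tilde{\cc} := (\cc \, (1+\beta V))^{1/2}$. By (1) and the Cauchy--Schwarz inequality,
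\begin{align*}
\cW_{\tilde{\cc}}(P^N(x,\cdot),P^N(y,\cdot))^2 \leq \cW_{\cc}(P^N(x,\cdot),P^N(y,\cdot)) \, (1 + \beta V/8 + \beta B).
\end{align*}
If $\cc < 1$, the right-hand side is at most $\frac{5}{8}\tilde{\cc}^2$. If $\cc = 1$ and $V > 8B$, it is at most $1 + \beta V/4 \leq \frac{1+2\beta B}{1+8\beta B} \tilde{\cc}^2$. If $\cc = 1$ and $V \leq 8B$, it is at most $(1-p)(1+p/2) \leq (1-p/2)\tilde{\cc}^2$. We iterate and use $\cc \leq \tilde{\cc} \leq (1+V)^{1/2}$.
\end{proof}

Let $\Omega$ be the Banach space of continuous paths $\omega : [0,T] \to \R^n$ with $\omega(0)=0$, equipped with the Wiener measure $\PP$. The next result compensates the compact part of a linearization by a shift of the noise. This strategy goes back to \cite{HM06, KNS}, and for equations without smoothing to \cite{CXZ, LL}. Our shift is piecewise constant, so that one continuous derivative is enough.

\begin{proposition}\label{prop-shift}
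Let $\cO \subset H \times \Omega$ be open, let $\Phi : \cO \to H$ be of class $C^1$, let $\cK \subset H$ be compact, and let $q > 0$. We suppose that for each $z \in \cK$ and almost all $\omega$ we have $(z,\omega) \in \cO$, and:
\begin{itemize}
\item $D_{\omega}\Phi(z,\omega)$ has dense range.
\item $D_x\Phi(z,\omega)$ is the sum of a compact operator and an operator of norm at most $q$.
\end{itemize}
Then for each $\epsilon > 0$ there are $r, C > 0$ with the following property. If ${\rm dist}(x,\cK) < r$ and $\|x-y\| < r$, there exist a Borel set $\Gamma \subset \Omega$ with $\PP(\Gamma) \geq 1-\epsilon$ and a Borel map $\Theta : \Omega \to \Omega$, equal to the identity outside $\Gamma$, such that
\begin{align*}
\|\Theta_* \PP - \PP\|_{\rm TV} &\leq C \|x-y\|, \\
\|\Phi(y,\Theta\omega) - \Phi(x,\omega)\| &\leq 2q \|x-y\|, \quad \omega \in \Gamma.
\end{align*}
\end{proposition}

\begin{proof}
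Since $\cK$ is compact, it suffices to fix $z \in \cK$ and to treat all $x,y$ in some ball around $z$. Let $E_k \subset \Omega$ be the space of paths which are linear between the points $jT2^{-k}$. These spaces increase, and their union is dense. We fix a countable set of operators consisting of a dense subset of each $L(H,E_k)$.

A compact operator is a norm limit of operators of finite rank. Hence, for almost all $\omega$ there is an operator $U$ in our countable set with $\|D_x\Phi + D_{\omega}\Phi \, U\| < 2q$ at $(z,\omega)$. By the mean value inequality there is a rational $\rho > 0$ such that all $\omega'$ near $\omega$ satisfy
\begin{align}\label{shift}
\|\Phi(y,\omega' + U(y-x)) - \Phi(x,\omega')\| \leq 2q\|x-y\| \quad \text{for all $x,y \in B_{\rho}(z)$.}
\end{align}
Thus, we find $\rho > 0$, operators $U_1,\ldots,U_J$ with values in a common space $E_k$, and open sets $G_1,\ldots,G_J \subset \Omega$ with $\PP(\bigcup_j G_j) > 1-\epsilon$, such that (\ref{shift}) holds with $U = U_j$ for all $\omega' \in G_j$.

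We write $\omega = (\omega_1,\omega_2)$, where $\omega_1 \in E_k$ is the linear interpolation of $\omega$ and $\omega_2 = \omega - \omega_1$. The two components are independent, and $\omega_1$ is standard Gaussian in suitable coordinates on $E_k$. Let $\Gamma_j^l$ be the union of all sets $I \times \{\omega_2\}$, where $I \subset [-l,l)^{\dim E_k}$ is a half-open dyadic cube of side $2^{-l}$ with $\bar{I} \times \{\omega_2\} \subset G_j$. These are Borel sets which increase to $G_j$ as $l \to \infty$. We fix $l$ such that $\Gamma := \bigcup_j \Gamma_j^l$ has probability at least $1-\epsilon$. For $\omega \in \Gamma$ we set $\Theta\omega := \omega + U_j(y-x)$, where $j$ is the least index with $\omega \in \Gamma_j^l$.

For fixed $\omega_2$, the map $\Theta$ translates each cube from a fixed finite family by a vector of length $O(\|x-y\|)$. The Gaussian density, multiplied by the indicator function of a cube, has bounded variation. Therefore, such a translation changes it by $O(\|x-y\|)$ in $L^1$. Summing over the cubes and integrating over $\omega_2$ completes the proof.
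\end{proof}

\section{Presentation of the stochastic wave equation}\label{sec-model}

In this section, we specify the model and state our main result. Let $M$ be a compact connected Riemannian manifold of dimension $d \leq 3$ with smooth, possibly empty boundary. Let $A := m - \Delta$ with the Dirichlet boundary condition. If $M$ is an interval, we also allow the Neumann condition at either end. We assume that the least eigenvalue $\lambda_1$ of $A$ is positive.

For $r \in \R$ let $V_r$ be the Sobolev space with norm $\|w\|_r := \|A^{r/2}w\|_{L^2}$, and let $\la \cdot,\cdot \ra$ be the pairing induced by $L^2 = V_0$. The state space $H := V_1 \times V_0$ is equipped with the Hilbert norm
\begin{align*}
\|x\|^2 := \|u\|_1^2 + \|v\|_0^2 + \gamma \la u,v \ra + \tfrac{\gamma^2}{2}\|u\|_0^2, \quad x = (u,v),
\end{align*}
which is equivalent to the usual one. Along the semigroup $(S_t)$ generated by $\mathcal{A}(u,v) := (v,-Au-\gamma v)$ the derivative of $\|x\|^2$ is $-\gamma(\|u\|_1^2 + \|v\|_0^2)$. Hence $\|S_t\| \leq e^{-\alpha t}$ for some $\alpha > 0$. Functions of $A$ act on both components and commute with $S_t$. We set $H_1 := V_2 \times V_1$ with $\|x\|_{H_1} := \|A^{1/2}x\|$.

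We fix $h \in V_1$ and make the following assumptions, where $K > 0$ and $\lambda \in [0,\lambda_1)$ are constants:
\begin{itemize}
\item[(F1)] $f : \R \to \R$ is real analytic and not linear, $f(0)=0$, and $|f'(s)| \leq K(1+s^2)$.
\item[(F2)] $f(b) - f(a) \geq -\min\{K(b-a), \, \lambda(b-a) + K\}$ for all $a < b$.
\item[(G1)] $g_1,\ldots,g_n \in C^{\infty}(M) \cap V_4$.
\item[(G2)] There is a set $M_0 \subset M$ of full measure such that the vectors $g(\xi), g(\xi') \in \R^n$ are linearly independent for all distinct $\xi,\xi' \in M_0$.
\end{itemize}
We may and will assume that $M_0$ is a countable union of compact sets.

\begin{remark}
The dissipativity condition {\rm (F2)} holds for every bounded Lipschitz function, for every $C^1$ function which is increasing outside a compact set, and for their sums. Examples for {\rm (F1), (F2)} are $\beta \sin s$, $\beta \tanh s$, $s \sqrt{1+s^2} - \beta s$ and $s^3 - \beta' s + \beta \sin s$ with arbitrary $\beta \neq 0$ and $\beta' \in \R$.

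On a smooth bounded domain in $\R^d$, conditions {\rm (G1), (G2)} hold with $n = d+1$ for $g(\xi) = \chi(\xi)(1,\xi_1,\ldots,\xi_d)$, where $\chi$ is smooth, positive in the interior and flat at the boundary. On $[0,\pi]$ with the Dirichlet condition we can take $g = (\sin \xi, \sin 2\xi)$, and on the torus the functions $1, \cos \xi_i, \sin \xi_i$.
\end{remark}

Since $V_1 \subset L^6$, the map $\cN(u,v) := (0,h-f(u))$ is of class $C^1$ on $H$, with $\|\cN'(x)\| \leq C(1+\|x\|^2)$. Equation (\ref{wave}) for $X = (u,\partial_t u)$ is understood as
\begin{align}\label{mild}
X_t = S_t x + \int_0^t S_{t-r}\cN(X_r)\,dr + Z_t,
\end{align}
where the stochastic convolution is given, for a path $\omega$ of $W$, by
\begin{align*}
Z_t := (0,g \cdot \omega(t)) + \int_0^t \mathcal{A}S_{t-r}(0,g \cdot \omega(r))\,dr .
\end{align*}
The map $\omega \mapsto Z$ is bounded and linear from $\Omega$ to $C([0,T];H_1)$. By the contraction principle and the implicit function theorem, the set $\cO$ of all $(x,\omega)$ for which (\ref{mild}) has a solution on $[0,T]$ is open, and $\Phi(x,\omega) := X_T$ is of class $C^1$ on $\cO$. By Lemma \ref{lem-energy}, for each $x$ the solution is almost surely global. We obtain a Feller semigroup $(P_t)_{t \geq 0}$ on $H$. Let $\cW$ be the Wasserstein distance for the metric $\min\{1,\|x-y\|\}$.

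\begin{theorem}\label{thm-main}
Suppose that {\rm (F1), (F2), (G1)} and {\rm (G2)} are satisfied. Then equation (\ref{wave}) has a unique invariant probability measure $\mu$ on $H$, and there are constants $C,c > 0$ such that
\begin{align*}
\cW(P_t(x,\cdot),\mu) \leq C(1+\|x\|^4)e^{-ct} \quad \text{for all $x \in H$ and $t \geq 0$.}
\end{align*}
\end{theorem}

\begin{remark}
The only polynomials satisfying {\rm (F1), (F2)} are cubic. We include them for completeness; for $f(s) = s^3$ see \cite{LL}. Analyticity is essential for our proof, and so the non-analytic functions $|s|^{\rho}s$ from \cite{Mart} are not covered. The constants $C,c$ come from a compactness argument and are not explicit.
\end{remark}

As in \cite{Tappe}, there is also a negative consequence for finite dimensional descriptions of the dynamics.

\begin{corollary}\label{cor-density}
We have $\mu(H_1) = 1$, and the image of $\mu$ under every continuous linear surjection $H \to \R^k$ has a Lebesgue density. In particular, every finite dimensional $C^1$ submanifold of $H$ is a $\mu$-null set.
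\end{corollary}

Both results are proved in Section \ref{sec-mixing}.

\section{Spreading of the noise}\label{sec-spread}

In this section, we verify the hypotheses of Proposition \ref{prop-shift} at regular initial states.

\begin{theorem}\label{thm-range}
Let $T > 0$ and $z \in H_1$. For almost all $\omega$ the following statements are true:
\begin{enumerate}
\item The operator $D_x\Phi(z,\omega) - S_T$ is compact.
\item The operator $D_{\omega}\Phi(z,\omega)$ has dense range in $H$.
\end{enumerate}
\end{theorem}

We prepare the proof with the announced strengthening of the observation from \cite{Tappe}. For $u = 0$ and $g(\xi) = (1,\xi)$ it is a form of the approximation theorem for ridge functions of Leshno, Lin, Pinkus and Schocken \cite{LLPS}.

\begin{proposition}\label{prop-dilates}
Let $\Psi : \R \to \R$ be continuous, of polynomial growth, and not a polynomial. Let $u \in L^{\infty}(M)$ and $\varphi \in L^1(M)$ be real-valued. If
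\begin{align*}
\R^n \ni \theta \mapsto \int_M \varphi(\xi) \Psi(u(\xi) + \theta \cdot g(\xi))\,d\xi
\end{align*}
is a polynomial, then $\varphi = 0$.
\end{proposition}

\begin{proof}
For $\chi \in C_c^{\infty}(\R^n \setminus \{0\})$ we define
\begin{align*}
w_{\chi}(\theta) := \int_{\R^n} \chi(\eta)e^{i\theta \cdot \eta}\,d\eta, \qquad
I_{\chi}(\xi) := \int_{\R^n} w_{\chi}(\theta)\Psi(u(\xi) + \theta \cdot g(\xi))\,d\theta .
\end{align*}
The function $w_{\chi}$ is a Schwartz function whose moments all vanish. Hence $I_{\chi}$ is bounded, and Fubini's theorem gives
\begin{align}\label{I-zero}
\int_M \varphi I_{\chi}\,d\xi = 0.
\end{align}
Let $\xi \in M_0$. The image of $w_{\chi}(\theta)d\theta$ under $\theta \mapsto \theta \cdot g(\xi)$ has a Schwartz density with Fourier transform $\tau \mapsto (2\pi)^n\chi(\tau g(\xi))$. Therefore
\begin{align}\label{I-formula}
I_{\chi}(\xi) = (2\pi)^n \, T_{\xi}\big[\tau \mapsto \chi(\tau g(\xi))\big],
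\end{align}
where the tempered distribution $T_{\xi}$ is the inverse Fourier transform of $\Psi(u(\xi)+\cdot)$.

Let $a$ be a smooth function on the projective space of $\R^n$, regarded as a function on $\R^n \setminus \{0\}$. By (\ref{I-formula}) we have $I_{a\chi}(\xi) = a(g(\xi))I_{\chi}(\xi)$. Applying (\ref{I-zero}) to $a\chi$, we see that the image of the measure $\varphi I_{\chi}d\xi$ under $\xi \mapsto \R g(\xi)$ is zero. By (G2) this map is continuous and injective on $M_0$. Thus, the measure vanishes on every compact subset of $M_0$, and $\varphi I_{\chi} = 0$ almost everywhere.

Suppose that $\varphi \neq 0$. Letting $\chi$ run through a countable dense set, we find $\xi \in M_0$ with $I_{\chi}(\xi) = 0$ for all $\chi$. Every function in $C_c^{\infty}(\R \setminus \{0\})$ is of the form $\tau \mapsto \chi(\tau g(\xi))$. Hence $T_{\xi}$ is supported in $\{0\}$, and $\Psi$ is a polynomial, which is a contradiction.
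\end{proof}

For the sine function we can replace (G2) by the weaker condition
\begin{itemize}
\item[(G2')] $g(\xi) \neq 0$ and $g(\xi) \neq \pm g(\xi')$ for all distinct $\xi,\xi' \in M_0$.
\end{itemize}

\begin{lemma}\label{lem-sine}
For $\Psi = \sin$, Proposition \ref{prop-dilates} holds under {\rm (G2')}.
\end{lemma}

\begin{proof}
The polynomial is bounded, and hence constant. Up to a factor, it is the Fourier transform of the measure $g_*(\varphi e^{iu}d\xi) - (-g)_*(\varphi e^{-iu}d\xi)$, which is therefore concentrated at $0$. Its two terms are carried by the disjoint sets $g(M_0)$ and $-g(M_0)$, which do not contain $0$. So both terms vanish. Since $g$ is injective on $M_0$, we get $\varphi = 0$.
\end{proof}

Our next task is to produce the Taylor coefficients of $f(u+\theta \cdot g)$. As in \cite{MP, HP, GH}, we use that a Brownian path is rough in every direction. Almost all $\omega$ have the following property:
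\begin{equation}\label{rough}
\begin{aligned}
&\text{If $r \in [0,T)$ is rational and $b \in \R^n$ satisfies} \\
&\text{$b \cdot (\omega(t)-\omega(r)) = O(t-r)$ as $t \downarrow r$, then $b=0$.}
\end{aligned}
\end{equation}
Indeed, the vectors $2^{j/2}(\omega(r+2^{1-j}) - \omega(r+2^{-j}))$ are independent and standard Gaussian, and hence almost surely dense in $\R^n$, whereas their inner products with such a vector $b$ tend to zero.

We fix $z \in H_1$ and a path $\omega$ such that (\ref{rough}) holds and the solution $X = (u,v)$ is bounded in $H_1$ on $[0,T]$. By Lemma \ref{lem-regular}, almost all $\omega$ are of this kind. Then $u$ is bounded in $V_2 \subset L^{\infty}$ and Lipschitz continuous in $V_1$, and $v - g \cdot \omega$ is Lipschitz continuous in $V_0$. Let $\varphi \in C([0,T];V_0) \cap C^1([0,T];V_{-1})$ solve the adjoint equation
\begin{align}\label{adjoint}
\ddot{\varphi} - \gamma\dot{\varphi} + A\varphi + f'(u)\varphi = 0 .
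\end{align}
Since $f'(u)$ is bounded, there is such a solution for all terminal data in $V_0 \times V_{-1}$, and $\ddot{\varphi}$ is bounded in $V_{-2}$.

\begin{lemma}\label{lem-bracket}
Let $\Psi \in C^{\infty}(\R)$ and $\psi \in C^{\infty}(M) \cap V_2$. If $t \mapsto \la \varphi,\Psi(u)\psi \ra$ has a Lipschitz continuous derivative, then $\la \varphi,\Psi'(u)\psi g_j \ra = 0$ on $[0,T]$ for $j = 1,\ldots,n$.
\end{lemma}

\begin{proof}
As $d \leq 3$, the function $\Psi(u)\psi$ is bounded in $V_2$, and its time derivative $\Psi'(u)\psi v$ is bounded in $V_1$. We have
\begin{align*}
\frac{d}{dt}\la \varphi,\Psi(u)\psi \ra = \la \dot{\varphi},\Psi(u)\psi \ra + \la \varphi,\Psi'(u)\psi v \ra .
\end{align*}
The first term is Lipschitz continuous, because $\dot{\varphi}$ is bounded in $V_{-1}$ and Lipschitz continuous in $V_{-2}$. Hence, so is the second. With $p := \Psi'(u)\psi$, its increment between $r$ and $t$ equals
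\begin{align*}
\la \varphi(t)-\varphi(r), p(t)v(t) \ra + \la \varphi(r),(p(t)-p(r))v(t) \ra + \la \varphi(r),p(r)(v(t)-v(r)) \ra .
\end{align*}
The first summand is $O(t-r)$, since $\varphi$ is Lipschitz continuous in $V_{-1}$. The second is $O(t-r)$, since in $L^4$ the function $p$ is Lipschitz continuous and $v$ is bounded. The third equals
\begin{align*}
\sum_{j=1}^n \la \varphi(r),p(r)g_j \ra (\omega_j(t)-\omega_j(r)) + O(t-r).
\end{align*}
By (\ref{rough}) the coefficients vanish for rational $r$, and by continuity for all $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-range}]
Let $J_t$ be the derivative of $X_t$ with respect to the initial state. Then $J_T - S_T = \int_0^T S_{T-r}\cN'(X_r)J_r\,dr$. Since $f'(u)$ is bounded and the embedding $V_1 \subset V_0$ is compact, dominated convergence shows that this operator maps weakly null sequences to null sequences. This proves the first statement.

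For a smooth path $k \in \Omega$ we have $D_{\omega}\Phi \, k = (w(T),\dot{w}(T))$, where
\begin{align*}
\ddot{w} + \gamma\dot{w} + Aw + f'(u)w = g \cdot \dot{k}, \quad w(0) = \dot{w}(0) = 0 .
\end{align*}
Let $\ell \in H^*$ vanish on the range. We choose the terminal data in (\ref{adjoint}) such that $\ell(w_0,w_1) = \la \varphi(T),w_1 \ra + \la \gamma\varphi(T) - \dot{\varphi}(T),w_0 \ra$. Integration by parts gives
\begin{align*}
0 = \ell(D_{\omega}\Phi \, k) = \sum_{i=1}^n \int_0^T \la \varphi,g_i \ra \dot{k}_i\,dt .
\end{align*}
Hence $\la \varphi,g_i \ra = 0$ on $[0,T]$ for all $i$. We have to show that $\varphi = 0$.

Suppose that $\psi \in C^{\infty}(M) \cap V_4$ satisfies $\la \varphi,\psi \ra = 0$ on $[0,T]$. By (\ref{adjoint}) we obtain $\la \varphi,f'(u)\psi \ra = -\la \varphi,A\psi \ra$, and this function has a Lipschitz continuous derivative, because $A\psi \in V_2$. Repeated use of Lemma \ref{lem-bracket} yields
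\begin{align}\label{brackets}
\la \varphi,f^{(k+1)}(u)\psi g_{j_1} \cdots g_{j_k} \ra = 0 \quad \text{on $[0,T]$}
\end{align}
for all $k \geq 1$ and all $j_1,\ldots,j_k$.

Assume first that $f$ is not a polynomial, and fix $t \in [0,T]$. Since $u(t)$ and $g$ are bounded, the function $\theta \mapsto \la \varphi(t),f(u(t)+\theta \cdot g) \ra$ is real analytic on $\R^n$. By (\ref{brackets}) with $\psi = g_i$, all its Taylor coefficients of order at least two vanish at the origin. So it is affine, and Proposition \ref{prop-dilates} gives $\varphi(t) = 0$.

If $f$ is a polynomial, then it is cubic, and we argue as in \cite{HM11}. Every monomial $\psi$ of odd degree in $g_1,\ldots,g_n$ belongs to $V_4$. Indeed, by (G1) and the product rule we have $\psi = \Delta\psi = 0$ on a Dirichlet boundary and $\psi' = \psi''' = 0$ at a Neumann end. By (\ref{brackets}) with $k=2$ and induction, $\varphi(t)$ is orthogonal to all these monomials. Hence $\la \varphi(t),\sin(\theta \cdot g) \ra = 0$ for all $\theta$, and Lemma \ref{lem-sine} gives $\varphi(t) = 0$.
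\end{proof}

\begin{remark}
Theorem \ref{thm-range} needs some separation condition. If a nontrivial isometry of $M$ preserves $A$, $g$, $h$ and $z$, then the range of $D_{\omega}\Phi(z,\omega)$ consists of invariant functions.
\end{remark}

\section{Existence of an accessible state}\label{sec-access}

In this section, we show that all solutions come close to a common state with positive probability. The deterministic equation may have several stable equilibria, so that it does not help to switch off the noise. Instead, we let $\theta$ in $f(u+\theta \cdot g)$ oscillate rapidly, in the spirit of the convexification method of Agrachev and Sarychev \cite{AS}. The averaged potential turns out to be convex.

\begin{proposition}\label{prop-access}
There exists $x_* \in H$ such that for every bounded set $\mathcal{B} \subset H$, every $\eta > 0$ and all sufficiently large integers $t_*$ we have
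\begin{align*}
\inf_{x \in \mathcal{B}} P_{t_*}(x,B_{\eta}(x_*)) > 0 .
\end{align*}
\end{proposition}

\begin{proof}
Since $g \neq 0$ almost everywhere, Fubini's theorem provides $e \in \R^n$ such that $G := e \cdot g \neq 0$ almost everywhere. We fix $\epsilon \in (0,1)$ with $\lambda + \epsilon K < \lambda_1$. Let $\zeta$ be a smooth $1$-periodic function with mean zero which vanishes near $0$ and has slope $1$ on an interval of length $1-\epsilon$. For $R > 0$ we define
\begin{align*}
\bar{f}(\xi,s) := \int_0^1 f(s + R\zeta(\tau)G(\xi))\,d\tau .
\end{align*}
We differentiate, apply (F2) on the interval where $\zeta' = 1$, and use $f' \geq -K$ elsewhere. This gives
\begin{align*}
\partial_s\bar{f} \geq -\lambda - \epsilon K - b_R, \quad \text{where $b_R := \min\{K,K/(R|G|)\}$.}
\end{align*}
We have $\int b_R w^2 \leq C\|b_R\|_0\|w\|_1^2$ and $\|b_R\|_0 \to 0$ as $R \to \infty$. Hence we can fix $R$ such that
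\begin{align*}
\bar{\cU}(w) := \frac{1}{2}\|w\|_1^2 + \int_M \int_0^{w(\xi)} \bar{f}(\xi,s)\,ds\,d\xi - \la h,w \ra
\end{align*}
is strongly convex on $V_1$. Let $w_*$ be its minimizer, and set $x_* := (w_*,0)$.

Let $\bar{w}$ solve the averaged equation $\partial_t^2\bar{w} + \gamma\partial_t\bar{w} + A\bar{w} + \bar{f}(\cdot,\bar{w}) = h$ with initial state $x \in \mathcal{B}$. We set $y := \bar{w} - w_*$ and
\begin{align*}
\bar{\cE} := 2(\bar{\cU}(\bar{w}) - \bar{\cU}(w_*)) + \|\dot{y}\|_0^2 + \gamma\la y,\dot{y} \ra + \tfrac{\gamma^2}{2}\|y\|_0^2 .
\end{align*}
Strong convexity gives $\la \bar{\cU}'(\bar{w}),y \ra \geq \bar{\cU}(\bar{w}) - \bar{\cU}(w_*) \geq c\|y\|_1^2$. Consequently, $\bar{\cE} \geq c\|(y,\dot{y})\|^2$ and
\begin{align*}
\frac{d}{dt}\bar{\cE} = -\gamma\|\dot{y}\|_0^2 - \gamma\la \bar{\cU}'(\bar{w}),y \ra \leq -c\bar{\cE}.
\end{align*}
Thus $(\bar{w},\partial_t\bar{w})$ stays bounded and converges to $x_*$, uniformly in $x \in \mathcal{B}$. We fix any integer $t_*$ at which the distance is below $\eta/3$ for all $x \in \mathcal{B}$.

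For $k \in \mathbb{N}$ let $\zeta_k(t) := R\zeta(kt)$ and $\omega_k := (\dot{\zeta}_k + \gamma\zeta_k)e$. If $u$ solves (\ref{wave}) with the path $\omega_k$, then $w := u - \zeta_k G$ solves
\begin{align*}
\partial_t^2 w + \gamma\partial_t w + Aw + f(w+\zeta_k G) + \zeta_k AG = h,
\end{align*}
and $(w,\partial_t w) = (u,\partial_t u)$ at integer times. The function $\bar{w}$ satisfies this equation up to the error $b(t,kt)$, where
\begin{align*}
b(t,\tau) := f(\bar{w}(t) + R\zeta(\tau)G) - \bar{f}(\cdot,\bar{w}(t)) + R\zeta(\tau)AG
\end{align*}
is periodic in $\tau$ with mean zero. By (F1), this expression grows at most quadratically in $\bar{w}$, and so it is a continuous function of $(\bar{w}(t),\tau) \in L^4 \times [0,1]$ with values in $V_0$. By the Arzel\`a--Ascoli theorem, the functions $\bar{w}$ with $x \in \mathcal{B}$ form a relatively compact subset of $C([0,t_*];L^4)$. Hence, the functions $(t,r,\tau) \mapsto S_{t-r}(0,b(r,\tau))$ are uniformly bounded and equicontinuous, and
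\begin{align*}
\sup_{x \in \mathcal{B}} \sup_{t \leq t_*} \bigg\| \int_0^t S_{t-r}(0,b(r,kr))\,dr \bigg\| \to 0 \quad \text{as $k \to \infty$.}
\end{align*}
Since $\cN$ is Lipschitz continuous on bounded sets, Gronwall's lemma shows that for a large fixed $k$ the path $\omega_k$ leads every $x \in \mathcal{B}$ into $B_{2\eta/3}(x_*)$ at time $t_*$, along uniformly bounded trajectories. Applying Gronwall's lemma to (\ref{mild}), we find a neighbourhood of $\omega_k$ whose paths lead every $x \in \mathcal{B}$ into $B_{\eta}(x_*)$. This neighbourhood has positive Wiener measure.
\end{proof}

\section{Exponential mixing}\label{sec-mixing}

In this section, we prove the results of Section \ref{sec-model}. Theorem \ref{thm-range} is only available on $H_1$, and a wave never enters $H_1$ unless it starts there. We therefore use the truncated norms
\begin{align*}
|x|_{\Lambda} := \|B_{\Lambda}x\|, \quad \text{where $B_{\Lambda} := \min\{A^{1/2},\Lambda\}$ and $\Lambda \geq 1$,}
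\end{align*}
which resemble those of the $I$-method \cite{CKSTT}. They are finite on $H$ and increase to $\|x\|_{H_1}$ as $\Lambda \to \infty$. Projecting onto the frequencies $A^{1/2} \leq \Lambda$, we see that
\begin{align}\label{near}
|x|_{\Lambda} \leq R \quad \text{implies} \quad {\rm dist}(x,\cK_R) \leq R/\Lambda,
\end{align}
where $\cK_R := \{z : \|z\|_{H_1} \leq R\}$ is compact in $H$. The estimates of Appendix \ref{app} are uniform in $\Lambda$, which allows us to choose $\Lambda$ after $R$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\cE$, $a$ and $\kappa_0$ be as in Lemma \ref{lem-energy}. We set $\kappa := \kappa_0/6$ and
\begin{align*}
Q(x) := e^{\kappa\cE(x)}(1+|x|_{\Lambda}).
\end{align*}
Let $X,Y$ be the solutions starting at $x,y$ with the same noise. Gronwall's lemma, applied up to the time at which their distance reaches $1$, gives
\begin{align}\label{lip}
\min\{1,\|X_t-Y_t\|\} \leq L_t\|x-y\|, \quad \text{where } L_t := \exp\bigg( C\int_0^t \cE(X_r)\,dr \bigg).
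\end{align}
By H\"older's inequality with three factors in $L^6(\PP)$ and Lemmas \ref{lem-energy} and \ref{lem-regular}, for all sufficiently small $s \geq 0$ we have
\begin{align}\label{master}
\|L_t^s Q(X_t)\|_{L^2(\PP)} \leq C e^{Cs(t+\cE(x)) + \kappa e^{-at/2}\cE(x)} \big( e^{-\alpha t/2}|x|_{\Lambda} + \cE(x)^8 \big),
\end{align}
where $C$ does not depend on $s,t,x,\Lambda$.

\emph{Step 1: Choice of the constants.} We fix such an $s \in (0,1]$ with $Cs \leq \min\{\alpha,\kappa\}/4$. For $e^{-at/2} \leq 1/4$, estimate (\ref{master}) with the exponents $0$ and $s$ gives
\begin{align*}
\E\,Q(X_t) &\leq C_1 Q(x), \\
\|L_t^s Q(X_t)\|_{L^2(\PP)} &\leq Ce^{\kappa\cE(x)/2}\big( e^{-\alpha t/4}|x|_{\Lambda} + e^{\alpha t/4}\cE(x)^8 \big),
\end{align*}
where $C_1$ is independent of $t$ and $\Lambda$. Hence, we can fix a large integer $T$ and then a constant $R \geq 1$, both independent of $\Lambda$, such that
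\begin{align}\label{drift}
(2e^{-\alpha T})^s \, \E\,Q(X_T) \leq \frac{Q(x)}{8} \quad \text{and} \quad \|L_T^s Q(X_T)\|_{L^2(\PP)} \leq \frac{Q(x)+R}{8}
\end{align}
for all $x \in H$. By Theorem \ref{thm-range}, we may apply Proposition \ref{prop-shift} with $\cK = \cK_R$, $q = e^{-\alpha T}$ and $\epsilon = (2R)^{-2}$. Let $r$ and $C_2$ be the resulting constants. Finally, we fix $\Lambda > \max\{1,R/r\}$ and $\delta \in (0,1]$ with $\delta \leq r^s$ and $C_2\delta \leq 1/8$, and define
\begin{align*}
\cc(x,y) := \min\{1,\delta^{-1}\|x-y\|^s Q(x)\}.
\end{align*}

\emph{Step 2: The hypotheses of Lemma \ref{lem-harris} for $P = P_T$.} Since $L_T \geq 1$, the first condition follows from (\ref{drift}). The sublevel sets of $Q$ are bounded, and $\cc \leq 1/2$ near $(x_*,x_*)$. Hence, the third condition follows from Proposition \ref{prop-access} by using independent noises.

For the second condition, let $\cc(x,y) < 1$, so that $\|x-y\| < \min\{1,r\}$. By (\ref{lip}) we have
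\begin{align}\label{sync}
\cc(X_T,Y_T) \leq \delta^{-1}\|x-y\|^s L_T^s Q(X_T);
\end{align}
note that the right-hand side is at least $1$ if $L_T\|x-y\| \geq 1$. If $Q(x) \geq R$, then (\ref{drift}) and (\ref{sync}) give $\E\,\cc(X_T,Y_T) \leq \cc(x,y)/4$.

If $Q(x) < R$, then ${\rm dist}(x,\cK_R) < r$ by (\ref{near}). Let $\Gamma$ and $\Theta$ be as in Proposition \ref{prop-shift}. Combining the pair $(\omega,\Theta\omega)$ with a maximal coupling of $\Theta_*\PP$ and $\PP$, we get
\begin{align*}
\cW_{\cc}(P_T(x,\cdot),P_T(y,\cdot)) \leq C_2\|x-y\| + \E\,\cc(\Phi(x,\omega),\Phi(y,\Theta\omega)).
\end{align*}
The first term is at most $C_2\delta\,\cc(x,y) \leq \cc(x,y)/8$. By (\ref{drift}), the set $\Gamma$ contributes at most
\begin{align*}
\delta^{-1}\|x-y\|^s(2e^{-\alpha T})^s \, \E\,Q(X_T) \leq \cc(x,y)/8
\end{align*}
to the expectation. Outside $\Gamma$ we have $\Theta\omega = \omega$. By (\ref{sync}), (\ref{drift}) and the Cauchy--Schwarz inequality, this part contributes at most $\delta^{-1}\|x-y\|^s\sqrt{\epsilon}\,R/4 \leq \cc(x,y)/8$. So the second condition is satisfied.

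\emph{Step 3: Conclusion.} We have $\cW \leq \cW_{\cc}$, and $\sup_t \E\,Q(X_t) \leq Ce^{2\kappa\cE(x)}$ by (\ref{master}). Thus, Lemma \ref{lem-harris} and the Markov property yield
\begin{align*}
\cW(P_t(x,\cdot),P_{t+t'}(y,\cdot)) \leq Ce^{-ct}\big( e^{\kappa\cE(x)} + e^{\kappa\cE(y)} \big) \quad \text{for all $t,t' \geq 0$.}
\end{align*}
Hence $P_t(x,\cdot)$ converges to a probability measure $\mu$ which does not depend on $x$, and $\cW(P_t(x,\cdot),\mu) \leq Ce^{-ct + \kappa\cE(x)}$. By the Feller property $\mu$ is invariant. It is the only invariant measure, because the convergence holds for every $x$.

Applying the last bound from time $t/2$ on and using Lemma \ref{lem-energy}, we obtain
\begin{align*}
\cW(P_t(x,\cdot),\mu) \leq Ce^{-ct/2}\exp\big(\kappa e^{-at/4}\cE(x)\big).
\end{align*}
If $e^{-at/4}\cE(x) \leq 1$, this is at most $Ce^{-ct/2}$. Otherwise we have $\cW \leq 1 \leq e^{-at/4}\cE(x)$. Since $\cE(x) \leq C(1+\|x\|^4)$, the proof is complete.
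\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-density}]
Lemma \ref{lem-regular} with $x=0$ gives $\int |x|_{\Lambda}\,\mu(dx) \leq C$ for all $\Lambda$, and so $\mu(H_1)=1$. Let $\pi : H \to \R^k$ be a continuous linear surjection, and let $z \in H_1$. By Theorem \ref{thm-range}, for almost all $\omega$ the derivative of $\pi\Phi(z,\cdot)$ is surjective on one of the spaces $E_j$ from the proof of Proposition \ref{prop-shift}. Preimages of null sets under a finite dimensional submersion are null sets. By Fubini's theorem, $\pi_*P_T(z,\cdot)$ has a density, and by invariance so does $\pi_*\mu$. Finally, $\pi$ maps a $C^1$ submanifold of dimension less than $k$ to a null set.
\end{proof}

\section{The sine-Gordon equation}\label{sec-sine}

In this section, we sharpen our result for $f(s) = \beta\sin s$ with $\beta \neq 0$.

\begin{theorem}\label{thm-sine}
For the sine-Gordon equation, Theorem \ref{thm-main} and Corollary \ref{cor-density} hold with {\rm (G2')} instead of {\rm (G2)}.
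\end{theorem}

\begin{proof}
Condition (G2) has been used in two places. In the proof of Theorem \ref{thm-range} we replace Proposition \ref{prop-dilates} by Lemma \ref{lem-sine}. In Section \ref{sec-access} we only needed that $g \neq 0$ almost everywhere.
\end{proof}

On an interval, (G2') is satisfied by one positive, strictly monotone function. This gives:

\begin{corollary}
Let $\gamma,l > 0$ and $\beta,\sigma \neq 0$ be arbitrary. The equation
\begin{align*}
\partial_t^2 u + \gamma\partial_t u - \partial_{\xi}^2 u + \beta\sin u = \sigma\sin\Big(\frac{\pi\xi}{2l}\Big)\dot{W}, \qquad u(t,0) = \partial_{\xi}u(t,l) = 0
\end{align*}
on $[0,l]$, driven by one real Brownian motion $W$, has a unique invariant measure and is exponentially mixing.
\end{corollary}

Note that the number of unstable directions at $u=0$ tends to infinity as $\beta \to -\infty$, while only the lowest mode is forced.

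\begin{appendix}

\section{Results about the growth of solutions}\label{app}

Here we prove the two a priori estimates used above. The first one is standard, see, e.g., \cite[Sec.~3]{Mart}. Let $F(s) := \int_0^s f$. By (F2), both $F(s)$ and $sf(s)-F(s)$ are bounded below by $-\lambda s^2/2 - K|s|$. As $\lambda < \lambda_1$, the potential $\cU(u) := \frac{1}{2}\|u\|_1^2 + \int_M F(u) - \la h,u \ra$ satisfies
\begin{align}\label{coercive}
\cU(u) \geq c\|u\|_1^2 - C \quad \text{and} \quad \la \cU'(u),u \ra \geq \cU(u) - C .
\end{align}
We define
\begin{align*}
\cE(u,v) := 2\,\cU(u) + \|v\|_0^2 + \gamma\la u,v \ra + \tfrac{\gamma^2}{2}\|u\|_0^2 + C_0,
\end{align*}
where $C_0$ is so large that $1 + c\|x\|^2 \leq \cE(x) \leq C(1+\|x\|^4)$.

\begin{lemma}\label{lem-energy}
For each $x \in H$ the solution is almost surely global. There are $a,\kappa_0,C > 0$ such that for all $\kappa \in (0,\kappa_0]$ and $t \geq 0$ we have
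\begin{align*}
\E\exp(\kappa\cE(X_t)) &\leq C\exp(\kappa e^{-at/2}\cE(x)), \\
\E\exp\bigg(\kappa\int_0^t \cE(X_r)\,dr\bigg) &\leq \exp\big(C\kappa(t+\cE(x))\big).
\end{align*}
Moreover, $\sup_t \E\,\cE(X_t)^q \leq C_q\cE(x)^q$ for all $q \geq 1$.
\end{lemma}

\begin{proof}
By It\^o's formula and (\ref{coercive}), for some $a > 0$ we have
\begin{align*}
d\cE = \Big( -\gamma\|v\|_0^2 - \gamma\la \cU'(u),u \ra + \sum_i \|g_i\|_0^2 \Big)dt + d\mathcal{M} \leq (C - a\cE)\,dt + d\mathcal{M},
\end{align*}
where $d\mathcal{M} = \sum_i \la 2v+\gamma u,g_i \ra dW^i$ satisfies $d[\mathcal{M}] \leq C\cE\,dt$. By stopping, there is no explosion. For small $\kappa$ and $\rho(r) := e^{-a(t-r)/2}$ we obtain
\begin{align*}
\kappa\cE(X_t) &\leq \kappa e^{-at/2}\cE(x) + C\kappa + \kappa\int_0^t \rho\,d\mathcal{M} - \frac{\kappa^2}{2}\int_0^t \rho^2 d[\mathcal{M}], \\
\frac{\kappa a}{2}\int_0^t \cE(X_r)\,dr &\leq \kappa\cE(x) + C\kappa t + \kappa\mathcal{M}_t - \frac{\kappa^2}{2}[\mathcal{M}]_t .
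\end{align*}
A stochastic exponential has expectation at most one, which gives the two exponential estimates. The moment bound follows from the first one with $\kappa = \kappa_0/\cE(x)$.
\end{proof}

For the second estimate we use the following Strichartz inequality. If $\partial_t^2 w - \Delta w = k$ on $[0,1] \times M$, with our boundary condition, then
\begin{align}\label{strichartz}
\|w\|_{L^4(0,1;L^{12})} \leq C\big( \|w(0)\|_1 + \|\partial_t w(0)\|_0 + \|k\|_{L^1(0,1;L^2)} \big).
\end{align}
For $d=3$ this is due to Blair, Smith and Sogge \cite[Thm.~1.1]{BSS}, and to Kapitanski \cite{Kap} if the boundary is empty. For $d \leq 2$ it follows from the embedding $V_1 \subset L^{12}$.

\begin{lemma}\label{lem-regular}
For each $q \geq 1$ there is a constant $C_q$ such that
\begin{align*}
\big(\E\,|X_t|_{\Lambda}^q\big)^{1/q} \leq e^{-\alpha t/2}|x|_{\Lambda} + C_q\cE(x)^8
\end{align*}
for all $x \in H$, $t \geq 0$ and $\Lambda \geq 1$. If $x \in H_1$, then almost surely $X$ is bounded in $H_1$ on compact time intervals.
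\end{lemma}

\begin{proof}
Let $B := B_{\Lambda}$ and $\Pi := e^{-A/\Lambda^2}$. The operator $\Pi$ is a contraction on $L^{12}$, and by the spectral theorem we have $\Lambda(1-\Pi) \leq B$ and $A^{1/2}\Pi \leq B$. Using (F1), H\"older's inequality with exponents $6$ and $3$, and the embedding $H^{1/2}(M) \subset L^3$, we obtain
\begin{align*}
\|Bf(u)\|_0 &\leq \Lambda\|f(u)-f(\Pi u)\|_0 + \|f(\Pi u)\|_1 \\
&\leq C(1+\|u\|_{L^{12}}^2)\big( \Lambda\|(1-\Pi)u\|_{1/2} + \|\Pi u\|_{3/2} \big) \\
&\leq C(1+\|u\|_{L^{12}}^2)\|Bu\|_{1/2}.
\end{align*}
Since $\|Bu\|_{1/2}^2 \leq \|Bu\|_0\|Bu\|_1 \leq \|u\|_1\|Bu\|_1$, Young's inequality gives
\begin{align}\label{tame}
|\cN(u,v)|_{\Lambda} \leq \frac{\alpha}{2}|(u,v)|_{\Lambda} + C(1+\|u\|_{L^{12}}^4)(1+\|u\|_1),
\end{align}
with $C$ independent of $\Lambda$. For $k \in \mathbb{N}_0$ we set
\begin{align*}
\Xi_k := 1 + \|X_k\| + \sup_{r \in [k,k+1]}\|Z_r\|_{H_1} + \int_k^{k+1}\|f(u(r))\|_0\,dr .
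\end{align*}
The first component of $X-Z$ solves the linear damped equation with force $h-f(u)$. Hence, by (\ref{mild}) and (\ref{strichartz}),
\begin{align*}
\sup_{r \in [k,k+1]}\|X_r\| + \|u\|_{L^4(k,k+1;L^{12})} \leq C\,\Xi_k .
\end{align*}
We insert (\ref{tame}) into (\ref{mild}) and apply Gronwall's lemma to $e^{\alpha t}|X_t-Z_t|_{\Lambda}$. This yields
\begin{align}\label{pathwise}
|X_t|_{\Lambda} \leq e^{-\alpha t/2}|x|_{\Lambda} + C\sum_{0 \leq k \leq t}e^{-\alpha(t-k)/2}\,\Xi_k^5 .
\end{align}
Letting $\Lambda \to \infty$ proves the second statement.

The Gaussian variables $Z_k$ have bounded second moments in $H_1$, and on $[k,k+1]$ the process $Z_r - S_{r-k}Z_k$ has the law of $Z$ on $[0,1]$. Thus, the supremum in $\Xi_k$ has moments of all orders, uniformly in $k$. Since $\|f(u)\|_0 \leq C\cE^{3/2}$, Lemma \ref{lem-energy} gives $\|\Xi_k\|_{L^q(\PP)} \leq C_q\cE(x)^{3/2}$ for all $q$. Now the first statement follows from (\ref{pathwise}).
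\end{proof}

\end{appendix}

\end{document}
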